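\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{Def}{Definition}
\newtheorem*{rem*}{\textsc{Remark}}
\newcommand{\e}{\varepsilon}
\newcommand{\bb}[1]{\mathbb{#1}}
\newcommand{\A}{\mathcal{A}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{String Equations, the Chebyshev Covering\\ and the Dubrovin Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Painlev\'e I is the case $p=2$ of the $(p,p+1)$ string equations, which describe the unitary
minimal models coupled to gravity. We prove the analogue of the Dubrovin conjecture for all of them:
every pole of the tritronqu\'ee solution lies in an open sector of opening $2\pi/(2p+1)$, and this
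sector is optimal. The proof rests on the Chebyshev covering of the sphere and on the positivity of the
Cartan matrix of type $A_p$. It uses no numerical estimate.
\end{abstract}

\section{Introduction}

The subject of this paper is the location of \emph{all} the poles, and not only the large ones, of a
distinguished solution of an equation of Painlev\'e type. The model case is Painlev\'e I (P-I),
$$y''=6y^2-\lambda ,$$
with its tritronqu\'ee solution, for which $y\sim-\sqrt{\lambda/6}$ in $|\arg\lambda|<4\pi/5$
\cite{boutroux,joshi}. Dubrovin, Grava and Klein \cite{dgk} conjectured that this sector contains no pole
at all. Masoero \cite{masoero} classified the poles by infinitely-sheeted coverings of the sphere,
which he approximated by Belyi functions. The conjecture was proved by Costin, Huang and Tanveer
\cite{cht}, by means of explicit approximate solutions with numerical error bounds.

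P-I is the first of an infinite sequence of equations. Fix $p\ge2$, let $q=p+1$, $\partial=d/d\lambda$, and
$$L=\partial^p+u_2\partial^{p-2}+\dots+u_p .$$
The $(p,p+1)$ \textit{string equation} of Douglas \cite{douglas}, with all lower times equal to zero, is
\begin{equation}\label{eq:string}
L^{q/p}=M+\gamma\lambda\,\partial^{1-p}+O(\partial^{-p}),\qquad \gamma=(-1)^p\frac{q}{6p},
\end{equation}
where $M$ is the differential part of the pseudodifferential operator $L^{q/p}$. It is a system of $p-1$
polynomial differential equations for $u=(u_2,\dots,u_p)$, of total order $p(p-1)$, and is an integrated form of
$[L,M]=\mathrm{const}$. The value of $\gamma\neq0$ can be changed by scaling. With our choice, $p=2$ is exactly
P-I for $y=-u_2/2$. The cases $p=3,4,\dots$ correspond to the Ising model, the tricritical Ising model, and so on.

Let $P,Q$ be the monic Chebyshev polynomials defined by
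\begin{equation}\label{eq:PQ}
P(k-k^{-1})=k^p+(-k)^{-p},\qquad Q(k-k^{-1})=k^q+(-k)^{-q},
\end{equation}
and write $P(\xi)=\xi^p+\sum_{j\geq 2}U^0_j\xi^{p-j}$. Thus $U_2^0=p$, and $U^0_j=0$ for odd $j$. We set
$$a=\Big(\frac\lambda6\Big)^{\frac1{2p}},\qquad
\Sigma=\Big\{\lambda\ne0:\ |\arg\lambda|<\frac{2\pi p}{2p+1}\Big\}.$$
The asymptotic condition that selects the unitary model \cite{dfk} is
\begin{equation}\label{eq:asym}
a^{-j}u_j(\lambda)\to U_j^0\quad\mbox{as }\lambda\to\infty,\qquad j=2,\dots,p .
\end{equation}

\begin{thm}\label{thm:main}
For every $p\ge2$, equation \eqref{eq:string} has a solution $u$, meromorphic in $\bb C$, with the following
properties.
\begin{itemize}
\item[(i)] It satisfies \eqref{eq:asym} uniformly in closed subsectors of $\Sigma$. It is the only solution
which is holomorphic for large $\lambda$ in the sector $|\arg\lambda|\le \pi p/(2p+1)$ and satisfies
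\eqref{eq:asym} uniformly there.
\item[(ii)] It has no pole in the closed sector $\overline\Sigma$, the origin included. That is, all the poles
of $u_2,\dots,u_p$ satisfy
$$|\arg(-\lambda)|<\frac{\pi}{2p+1}.$$
\item[(iii)] Every open sector that contains a boundary ray of $\Sigma$ contains infinitely many poles.
\end{itemize}
\end{thm}

We call $u$ the \textit{tritronqu\'ee solution}. For $p=2$, part (ii) is the Dubrovin conjecture, and we obtain a
proof independent of \cite{cht}. For $p\ge3$ we know of no earlier result that excludes poles from a whole sector.

\paragraph{An Example.} By uniqueness, the formal adjoint of $L$ is $(-1)^pL$. For $p=3$ this means $u_3=u_2'/2$,
and \eqref{eq:string} reduces to Cosgrove's equation F-VI \cite{cosgrove} for $y=-u_2/3$,
$$y''''=18yy''+9y'^2-24y^3-4\lambda .$$
The tritronqu\'ee solution $y\sim-(\lambda/6)^{1/3}$ is therefore holomorphic in $|\arg\lambda|\le6\pi/7$.

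\medskip
Statements of the same kind were conjectured by Novokshenov \cite{novokshenov} for truncated solutions of the
Painlev\'e equations, and by Grava, Kapaev and Klein \cite{gkk} for the second member of the P-I hierarchy.
Besides \cite{cht}, the closest theorems are those of Bertola \cite{bertola} and of Huang, Xu and Zhang \cite{hxz}
for Painlev\'e II, and that of Claeys and Vanlessen \cite{cv} on real poles. All of them concern equations with a
Lax pair of rank two, whereas the Lax pair of \eqref{eq:string} has rank $p$ \cite{moore}. For $p=3$, the
Riemann-Hilbert problem and the asymptotics of a special solution are studied in \cite{hayford1,hayford2,dhl}.

The proof of (ii) has three steps.
\begin{itemize}
\item[I] Poles can occur only where a linear problem for $p$ entire functions has a non-zero solution with fast
decay. We normalize this problem on the Chebyshev covering. Since that covering is a Belyi function, its $p-1$
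finite critical points lie over just two values. The problem splits into $p-1$ blocks, placed alternately in two
half-planes, and the half-planes are disjoint as long as $\lambda\in\overline\Sigma$.
\item[II] For $\lambda\in\partial\Sigma$ the half-planes share their boundary line. Cauchy's theorem then gives
an a priori estimate, uniform in $|\lambda|$, because the Cartan matrix of $A_p$ is positive definite.
\item[III] The estimate survives a linear deformation of the problem to a trivial one. The maximum principle in
$\lambda$ and the continuity method carry it to the interior of $\Sigma$.
\end{itemize}
We borrow several ideas. The normalization is the $g$-function method \cite{dvz}. Pairing a solution with its
reflection goes back to Zhou's vanishing lemma \cite{zhou}, although our problem lacks the symmetry that lemma
requires. The role of Chebyshev polynomials, of the Dynkin chain and of its positive eigenvector in the unitary
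models is known from \cite{dfk,kostov}.

Section 2 deals with uniqueness. Section 3 introduces the monodromy problem, and Section 4 the Chebyshev covering.
Section 5 contains the main estimate. Theorem \ref{thm:main} is proved in Section 6. Throughout we write
$$\theta=\frac1p,\qquad t=\frac{24}{q}\,a^{2p+1},\qquad \mu_k=\sin\frac{\pi k}p ,$$
so that $\Sigma$ is the sector $|\arg t|<\pi$.

\section{String Equations and the Tritronqu\'ee Solution}

Let $\Omega_n[u]$ be the coefficient of $\partial^{-n}$ in $L^{q/p}$. It is a differential polynomial, homogeneous of
weight $q+n$ if $u_j^{(l)}$ has weight $j+l$. Equation \eqref{eq:string} reads
$\Omega_n[u]=\gamma\lambda\delta_{n,p-1}$ for $1\le n\le p-1$.

Put $U_j=a^{-j}u_j$. Since $dt/d\lambda=\kappa a$ with $\kappa=2(2p+1)/(pq)$, the equation becomes
\begin{equation}\label{eq:boutroux}
\Omega_n[U]+t^{-1}R_n=6\gamma\,\delta_{n,p-1}.
\end{equation}
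Here the derivation is $\kappa\, d/dt$, and $R_n$ is a differential polynomial in $U$ with terms of weight less than
$q+n$ and coefficients polynomial in $1/t$. By \eqref{eq:PQ},
\begin{equation}\label{eq:DZ}
P^{q/p}=Q+6\gamma\,\xi^{1-p}+O(\xi^{-p}).
\end{equation}
So $U^0$ is a constant solution of the limiting system $\Omega_n[U]=6\gamma\delta_{n,p-1}$.\footnote{By the
Riemann-Hurwitz formula, \eqref{eq:DZ} also shows that $P^q/Q^p$ is a Belyi function.}
Let $A(\nu)$ be the symbol of the linearization of $(\Omega_1,\dots,\Omega_{p-1})$ at $U^0$. Its entry $A_{nj}$ is a
polynomial in $\nu$ of degree at most $q+n-j$.

\begin{lem}\label{lem:symbol}
The zeros of $\det A(\nu)$ are purely imaginary and different from $0$. Moreover
$(A^{-1})_{jn}=O(\nu^{\,j-q-n})$ as $\nu\to\infty$.
\end{lem}
\begin{proof}
Vary $L=P(\partial)$ by $e^{\nu\lambda}f(\partial)$, with $\deg f\le p-2$, and let $e^{\nu\lambda}r(\partial)$ be the
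variation of $L^{q/p}$. Put $P_\nu=(P(\xi+\nu)-P(\xi))/\nu$, and define $Q_\nu$ likewise. From $[L,L^{q/p}]=0$ and
\eqref{eq:DZ} we get $r=fQ_\nu/P_\nu+O(\xi^{-p})$, also for $\nu=0$ by continuity. As $\deg P_\nu=p-1$, the equation
$A(\nu)f=0$ says that $P_\nu$ divides $fQ_\nu$. If $f\neq 0$, then $P_\nu$ and $Q_\nu$ have a common root $\xi$.

Now $P(2i\cos\phi)=2i^p\cos p\phi$, and similarly for $Q$. Hence $P'$ and $Q'$ have no common root, and $\nu\ne0$.
Write $\xi=2i\cos\phi$ and $\xi+\nu=2i\cos\phi'$. Then $p\phi\equiv\pm p\phi'$ and $q\phi\equiv\pm q\phi'$ modulo
$2\pi$. Equal signs would give $\nu=0$. Opposite signs force $\phi,\phi'$ to be real, so that $\nu\in i\bb R$.

The coefficients of $\nu^{q+n-j}$ in $A_{nj}$ form the symbol, at $\nu=1$, of the linearization at $u=0$. This matrix
is invertible by the same argument, because $(\xi+1)^p-\xi^p$ and $(\xi+1)^q-\xi^q$ have no common root. Cramer's rule
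gives the last assertion.
\end{proof}

\begin{lem}\label{lem:unique}
Let $\Pi$ be a closed half-plane of the variable $t$, bounded by a line through $0$ other than the real axis. Two
solutions of \eqref{eq:boutroux} that are holomorphic for large $t\in\Pi$ and tend to $U^0$ uniformly there coincide.
\end{lem}
\begin{proof}
Take a line in $\Pi$, parallel to $\partial\Pi$ and far from it. By Cauchy's estimates, the difference $w$ of the two
solutions is bounded on the line together with all its derivatives. It satisfies $A(\kappa\,d/dt)w=Bw$, where $B_{nj}$
is a differential operator of order at most $q+n-j$. The coefficients of $B$ and their derivatives tend to zero
uniformly as the line recedes.

The Fourier modes on the line correspond to $\nu$ in a line through $0$ different from $i\bb R$. There, by Lemma
\ref{lem:symbol}, $\nu^l(A^{-1})_{jn}$ with $l\le 2p-j$ is a polynomial of degree at most $p-1-n$ plus a proper rational
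function without poles. The latter acts by convolution with an integrable function. Hence, in supremum norms,
$$\sum_j\|w_j\|_{C^{2p-j}}\le C\sum_n\|(Bw)_n\|_{C^{p-1-n}}\le o(1)\sum_j\|w_j\|_{C^{2p-j}},$$
and $w=0$.
\end{proof}

The next lemma will give part (iii) of the Theorem. Its proof uses a rescaling in the manner of Zalcman \cite{zalcman}.

\begin{lem}\label{lem:extend}
Let a solution of \eqref{eq:boutroux} be holomorphic for large $t$ in an open sector, and tend to $U^0$ along one
ray of that sector. Then it tends to $U^0$ uniformly in every closed subsector.
\end{lem}
\begin{proof}
We first show that $V=0$ is the only constant solution of $\Omega_1=\dots=\Omega_{p-1}=0$. Such a solution gives monic
polynomials with $P_1^{q/p}=Q_1+O(\xi^{-p})$. The polynomial $pP_1Q_1'-qP_1'Q_1$ is then $O(1/\xi)$, hence zero. So
$P_1^q=Q_1^p$. Thus $P_1$ is the $p$-th power of a linear polynomial, and $P_1=\xi^p$.

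Let $N(t)=\max_j|U_j(t)|^{1/j}$, and suppose that $N(t_l)\to\infty$ for some $t_l\to\infty$ in a closed subsector. Let
$t_l'$ maximize $(1-|t-t_l|)N(t)$ on $|t-t_l|\le1$, and put $N_l=N(t_l')$. The functions $N_l^{-j}U_j(t_l'+s/N_l)$ are
bounded by $2^j$ on discs that exhaust the $s$ plane. A subsequence converges to a bounded entire function $V\ne0$.
Then $V$ is constant, and $\Omega_n[V]=0$ by homogeneity. This is impossible.

So $U$ is bounded at infinity in closed subsectors, and its derivatives tend to zero there. Its limit set in a closed
subsector containing the given ray is connected, contains $U^0$, and consists of constant solutions of the limiting
system. Among these $U^0$ is isolated, since $A(0)$ is invertible.
\end{proof}

\section{The Monodromy Problem}\label{sec:monodromy}

Let $z=\zeta^p$ and $\varphi=p\arg\zeta\in[-\pi p,\pi p]$, and put
$$\Theta(\zeta)=i\,(b\,\zeta^{2p+1}-\lambda\zeta),\qquad b=\frac{6p}{q(2p+1)} .$$
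Given entire functions $X=(X_1,\dots,X_p)$ of $z$, we set $X_0=X_{p+1}=0$ and
$$Y_k=(-1)^k(X_{k+1}-X_k),\qquad 0\le k\le p .$$
We assemble them into one sectionally holomorphic function of $\zeta$:
\begin{equation}\label{eq:m}
m_X(\zeta)=\zeta^{\frac{p-1}2}e^{-\Theta(\zeta)}\times
\begin{cases}
X_k(z), & -\pi k\le\varphi\le-\pi(k-1),\\
Y_k(z), & |\varphi-\pi k|\le\frac\pi2,\quad 0\le\varphi\le\pi p .
\end{cases}
\end{equation}

\begin{Def}
We call $X$ a normalized solution if $m_X=1+O(1/\zeta)$ as $\zeta\to\infty$, and a null solution if $m_X=O(1/\zeta)$.
We call $\lambda$ regular if $X=0$ is the only null solution.
\end{Def}

Since $Y_0=X_1$ and $Y_p=(-1)^{p-1}X_p$, the function $m_X$ has no jump on the real $\zeta$ axis. Its jumps come from
\begin{equation}\label{eq:jumps}
\begin{aligned}
X_{k+1}-X_k&=(-1)^kY_k &&\mbox{on }\varphi=-\pi k,&& 1\le k\le p-1,\\
Y_{k+1}-Y_k&=(-1)^k(X_k-X_{k+2}) &&\mbox{on }\varphi=\pi(k+\tfrac12),&& 0\le k\le p-1 .
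\end{aligned}
\end{equation}
If $\zeta^\pm$ are the points with $|z|=r$ and $\varphi=\psi\pm\pi k$, then
\begin{equation}\label{eq:diffTheta}
\Theta(\zeta^-)-\Theta(\zeta^+)=2\mu_k\big(b\,(re^{i\psi})^{2+\theta}-\lambda(re^{i\psi})^{\theta}\big).
\end{equation}
Taking $\psi=0$ and $\psi=\pm\pi/2$, we see that the exponentials attached to the right hand sides of \eqref{eq:jumps}
are exponentially small relative to those on the left. This remains true while $\varphi$ differs from the jump ray by
less than
$$\delta_0=\frac{\pi(p-1)}{4p+2}.$$
Therefore \textit{the asymptotics of each $X_k$ and $Y_k$ persists when its $\varphi$-interval is enlarged by any angle
smaller than $\delta_0$.}

We use the following standard form of the Fredholm alternative \cite{zhou,fikn}. Consider a matrix Riemann-Hilbert
problem on a circle and finitely many rays issuing from it. Assume that the jumps have determinant $1$, are entire in
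$\lambda$, and have cyclic product $I$ at every node. Assume also that they are holomorphic in $z$ near each closed arc
and in a sector around each ray, where they tend to $I$ exponentially, locally uniformly in $\lambda$. Then a solution
$I+O(1/z)$ exists, and is unique, if and only if there is no non-zero solution $O(1/z)$. If this holds for one
$\lambda$, it holds outside a discrete set. The solution is then meromorphic in $\lambda\in\bb C$ and holomorphic outside
that set. The same is true of the coefficients of its asymptotic expansion in $1/z$, which is locally uniform in
$\lambda$ outside that set.

\begin{lem}\label{lem:BA}
Suppose that some $\lambda$ is regular. Then there is a unique normalized solution $X$ for every regular $\lambda$.
There is a solution of \eqref{eq:string}, meromorphic in $\bb C$ and holomorphic at all regular points, such that
$LX=(-i)^pzX$.
\end{lem}
\begin{proof}
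Let $z$ lie in one of the four quadrants, $|z|>1$, and let $\zeta_1,\dots,\zeta_p$ be its $p$-th roots. At these points
\eqref{eq:m} involves the $X_k$ of one parity and, for each missing $X_j$, exactly one of $Y_{j-1},Y_j$. These $p$
functions thus form a row $XB$, with $B$ constant and invertible. Define the row $\mathbf m(z)$ by
$m_X(\zeta_l)=\sum_{j=0}^{p-1}\mathbf m_j(z)\zeta_l^j$. Then
$$\mathbf m=XT,\qquad T=B\operatorname{diag}\big(\zeta_l^{(p-1)/2}e^{-\Theta(\zeta_l)}\big)V^{-1},$$
where $V$ is the Vandermonde matrix. Since $\sum_l\Theta(\zeta_l)=0$, $\det T$ is constant in each quadrant. By
\eqref{eq:jumps} the jumps $T_-^{-1}T_+$ on the four rays are unipotent and exponentially close to $I$. In particular
the four constants agree. In $|z|<1$ let $T$ be a scalar matrix with the same determinant.

The jumps $T_-^{-1}T_+$ satisfy the hypotheses above, and the rows with these jumps are the rows $XT$ with $X$ entire.
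Null solutions correspond to $\mathbf m=O(1/z)$. The first row of the matrix solution gives a normalized solution, with
$m_X\sim1+\sum_{n\ge1}m_n(\lambda)\zeta^{-n}$ and with meromorphic $m_n$.

We conclude by the usual dressing argument \cite{sw,ks}. Let $\xi=-i\zeta$, so that $\partial\Theta=\xi$, and let
$\Psi=\zeta^{(1-p)/2}e^\Theta(1+\sum m_n\zeta^{-n})$ be the formal expansion. Put $K=1+\sum m_n(i\partial)^{-n}$ and
$\Lambda=K\partial K^{-1}=\partial+O(\partial^{-1})$. Then $\Lambda\Psi=\xi\Psi$. Let $L$ and $M$ be the differential
parts of $\Lambda^p$ and $\Lambda^q$, and let $E=\xi^p=(-i)^pz$. The vector $LX-EX$ is a null solution, hence zero.
Therefore $L=\Lambda^p$. Since $(-1)^{p}(2p+1)b=1/\gamma$,
$$-p\gamma\,\frac{d\Psi}{dE}=\big(\xi^q-\gamma\lambda\,\xi^{1-p}+O(\xi^{-p})\big)\Psi .$$
So $MX+p\gamma\,dX/dE$ is a null solution too, and vanishes. It follows that
$(\Lambda^q-M)\Psi=(\gamma\lambda\xi^{1-p}+O(\xi^{-p}))\Psi$, which is \eqref{eq:string}.
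\end{proof}

\section{The Chebyshev Covering}

For $\lambda\ne0$ we put
$$z=2a^p\cosh s,\qquad\zeta=a\,e^{\theta s}(1+e^{-2s})^\theta\quad(\Re s>0).$$
The map $\cosh\theta s\mapsto\cosh s$ is the Chebyshev covering of degree $p$. Its finite critical points
$s=\pm i\pi k$, $1\le k\le p-1$, lie over $z=(-1)^k2a^p$. Define
\begin{align*}
g(s)&=\frac{it}2\Big(\frac{\cosh(2+\theta)s}{2+\theta}-\frac{\cosh\theta s}\theta\Big), &
G(\sigma)&=\frac{\sinh(2+\theta)\sigma}{2+\theta}-\frac{\sinh\theta\sigma}\theta .
\end{align*}
The function $g$ is even and $2\pi ip$-periodic. Direct computation gives
\begin{gather}
g(s)=\Theta(\zeta)+O(1/\zeta)\quad(\Re s\to+\infty),\qquad
\partial_\lambda g\big|_z=-2ia\cosh\theta s,\label{eq:g1}\\
g(\sigma-i\pi k)-g(\sigma+i\pi k)=t\mu_kG(\sigma).\label{eq:g2}
\end{gather}
The map $Z=\cosh\sigma$ identifies the half-strip $\Re\sigma>0$, $|\Im\sigma|<\pi$ with
$\bb C\setminus(-\infty,1]$. We regard $G$ also as a function of $Z$, and set
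$$H(Z)=\frac{G}{(Z-1)^2}.$$
We have $dG/d\sigma=2\sinh((1+\theta)\sigma)\sinh\sigma$. So $G$ has no critical point in the half-strip, and
$G\sim\frac23(1+\theta)\sigma^3$ at $0$. It is positive for $\sigma>0$ and imaginary for imaginary $\sigma$. Moreover
\begin{equation}\label{eq:left}
\Re G(\sigma\pm i\pi)=\cos(\pi\theta)\,G(\sigma)\ge0,\qquad\sigma>0 .
\end{equation}

\begin{lem}\label{lem:H}
$\Re H>0$ on $\bb C\setminus(-\infty,1]$. For each $\delta>0$ there is $c>0$ such that
$\Re H\ge c\,|Z-1|^{-1/2}$ when $|\arg(Z-1)|\le\pi-\delta$.
\end{lem}
\begin{proof}
By the properties just listed, $\Re H\ge0$ on the boundary of $\{\Re\sigma>0,\ 0<\Im\sigma<\pi\}$. At $0$ we have
$H=C/\sigma+O(\sigma)$, and at infinity $H\sim C'e^{\theta\sigma}$, with $C,C'>0$ and $\theta\le\frac12$. The
Phragm\'en-Lindel\"of principle and the reality of $H$ give the first claim. The second follows from the first and the
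two asymptotic formulas.
\end{proof}

Let $h$ belong to the Hardy space $H^1$ of the upper half-plane \cite{garnett}. Its primitive $W$ vanishing at infinity
is continuous on the closed half-plane, and $W(x)=\int_{-\infty}^xh=-\int_x^\infty h$ for real $x$. Hence
\begin{equation}\label{eq:half}
\sup|W|\le\tfrac12\|h\|_{L^1(\bb R)} .
\end{equation}
The next lemma shows that the constant $\frac12$ is not spoiled by the oscillating factor that we shall meet.

\begin{lem}\label{lem:H1}
For $\tau>0$ and $h\in H^1$,
$$\Big|\int_1^{1+i\infty}(1-e^{\tau G})\,h\,dZ\Big|\le\tfrac12\|h\|_{L^1(\bb R)}.$$
\end{lem}
\begin{proof}
A curve $\ell$ on which $G$ is real and negative leaves $\sigma=0$ at the angle $\pi/3$. It cannot meet the real or the
imaginary axis. Nor can it meet the line $\sigma=x+i\pi/2$, on which
$$\Im G=-\sin\frac{\pi\theta}2\Big(\frac{\cosh(2+\theta)x}{2+\theta}+\frac{\cosh\theta x}\theta\Big)<0 .$$
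As there are no critical points, $\ell$ runs to infinity in the first quadrant of the $Z$ plane. Along it $G$ decreases
from $0$ to $-\infty$, and $\arg Z\to\pi/(2+\theta)$.

Integration by parts turns our integral into $\int W\,d(e^{\tau G})$. Since $e^{\tau G}$ decays exponentially between
the vertical ray and $\ell$, we may integrate along $\ell$ instead. There $-d(e^{\tau G})$ is a probability measure, and
\eqref{eq:half} applies.
\end{proof}

\section{A Chain of Hardy Spaces}

Let $H_\pm\subset L^2(\bb R)$ be the Hardy spaces of the upper and lower half-planes of a variable $v$. Let $D_1,D_2$ be
the first and second quadrants and $\Gamma=i\bb R_+$. The space $H^2(D_j)$ consists of the holomorphic functions whose
$L^2$ norms on the rays from $0$ are bounded. We use the following classical facts.
\begin{itemize}
\item Restriction from $H_+$ to $H^2(D_j)$ is bounded, and elements of $H^2(D_j)$ have $L^2$ boundary values.
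Cauchy's theorem holds for the product of two of them.
\item The Cauchy integral maps $L^2(\Gamma)$ boundedly into $H^2(D_1)\oplus H^2(D_2)$, and produces a pair with a
prescribed jump on $\Gamma$. A pair with no jump belongs to $H_+$.
\end{itemize}

Let $\Im\omega\ge0$, $\omega\ne0$, and $0\le\e\le1$. Put $(Sf)(v)=f(-v-2\omega)$. This is a contraction from $H_-$ to
$H_+$. For $v\in\bb R\cup\Gamma$ and $0\le k\le p$ define
\begin{equation}\label{eq:c}
c_k(v)=1-\e+\e\exp\big(-\mu_k|v|^2H(1+v/\omega)\big).
\end{equation}
For real $\omega$ we take the limit from $\Im\omega>0$. By Lemma \ref{lem:H}, $|c_k|\le1$. Also $c_0=c_p=1$.

Let $\mathcal H$ be the Hilbert space of all collections
$$x=(e_k,\alpha_k,\beta_k,\rho_k,\hat\rho_{k+1})_{k=1}^{p-1}\in
\big(H_+\oplus H^2(D_2)\oplus H^2(D_1)\oplus H_-\oplus H_-\big)^{p-1}.$$
We set $\hat\rho_1=\rho_p=0$ and
$$F_k=\rho_k+S\hat\rho_k,\qquad\hat F_k=\hat\rho_k+S\rho_k,\qquad1\le k\le p .$$
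Thus $F_k$ and $\hat F_k$ are the traces of one Hardy function on the two edges of the strip $-2\Im\omega<\Im v<0$. The
operator $\A_\e(\omega)$ sends $x$ to the following $L^2$ functions, for $1\le k\le p-1$:
\begin{equation}\label{eq:A}
\begin{aligned}
&F_k-\alpha_k, &&\hat F_{k+1}+e_k+c_k\alpha_k &&\mbox{on }\bb R_-,\\
&\hat F_{k+1}-\beta_k, &&F_k+e_k+c_k\beta_k &&\mbox{on }\bb R_+,\\
&\alpha_k+\beta_k+c_ke_k && &&\mbox{on }\Gamma .
\end{aligned}
\end{equation}
It is uniformly bounded, affine in $\e$, holomorphic in $\Im\omega>0$, and strongly continuous up to
$\bb R\setminus\{0\}$.

\subsection{The estimate on the boundary}

\begin{lem}\label{lem:boundary}
There is a constant $C_0$, depending only on $p$, such that $\|x\|\le C_0\|\A_\e(\omega)x\|$ for all $x\in\mathcal H$,
$\e\in[0,1]$ and real $\omega\ne0$.
\end{lem}
\begin{proof}
Apply $f(v)\mapsto\overline{f(-\bar v)}$ to all the functions, and exchange $e_k\leftrightarrow e_{p-k}$,
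$\alpha_k\leftrightarrow\beta_{p-k}$, $\rho_k\leftrightarrow\hat\rho_{p+1-k}$. This replaces $\omega$ by $-\bar\omega$.
We may therefore assume $\omega>0$.

We pass to the variable $Z=1+v/\omega$, which multiplies all norms by the same factor. Now $\Gamma=1+i\bb R_+$, oriented
upwards. We write
$$I=(-1,1),\qquad J=(1,\infty),\qquad\check f(Z)=f(-Z),\qquad\tilde f(Z)=\overline{f(-\bar Z)} .$$
Then $\hat F_k=\check F_k$, $F_1\in H_-$ and $F_p\in H_+$. The map $f\mapsto\tilde f$ preserves $H_+$, and on the real line
$\tilde f$ is the conjugate of $\check f$. The exponential in \eqref{eq:c} equals $e^{-\omega^2\mu_kG}$ on $\bb R$ and
$e^{\omega^2\mu_kG}$ on $\Gamma$. We need only three properties of the $c_k$:
\begin{itemize}
\item[(a)] $|c_k|\le1$, and $c_0=c_p=1$.
\item[(b)] On $J$ we have $c_k>0$, and $|\check c_k|^2\le c_{k-1}c_{k+1}$ for $1\le k\le p-1$.
\item[(c)] $|\int_\Gamma(1-c_k)h\,dZ|\le\frac12\|h\|_{L^1(\bb R)}$ for $h\in H^1$.
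\end{itemize}
For $\e=1$, (b) holds with equality, by \eqref{eq:left} and $\mu_{k-1}+\mu_{k+1}=2\cos(\pi\theta)\mu_k$. For other $\e$ it
follows by the Cauchy-Schwarz inequality. Property (c) is Lemma \ref{lem:H1}.

Let $y=\A_\e(\omega)x$ and $\Delta=\|x\|\,\|y\|$. Then $\|y\|^2=O(\Delta)$ and $\Delta=O(\|x\|^2)$. The sign $\approx$
denotes equality up to a function of $L^2$ norm $O(\|y\|)$. All implied constants depend only on $p$.

\smallskip
\textit{Step 1: the relations.} Put $e_0=-\check F_1\in H_+$ and $e_{-1}=e_p=F_0=0$. On $J$ define
$$b_k=\check F_{k+1}\quad(0\le k\le p-1),\qquad b_p=-F_p,\qquad b_{-1}=b_{-2}=0 .$$
For $1\le k\le p$, \eqref{eq:A} and these definitions give
\begin{align}
F_k&\approx-\check e_{k-1}-\check c_{k-1}\check F_{k-1} &&\mbox{on }I\cup J,\label{eq:r1}\\
F_k&\approx-e_k-c_kb_k &&\mbox{on }J.\label{eq:r2}
\end{align}
Consequently, for $0\le k\le p$,
\begin{equation}\label{eq:r3}
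\check e_{k-1}-e_k\approx d_k:=c_kb_k-\check c_{k-1}b_{k-2}\qquad\mbox{on }J,
\end{equation}
where the last term is absent for $k=0,1$.

For $1\le k\le p$ let $h_k=F_k$ on $(-\infty,1)$ and $h_k=-b_k$ on $J$. Then $h_p=F_p\in H_+$. For $k<p$ we have
$h_k\approx\alpha_k$ on $(-\infty,1)$ and $h_k\approx-\beta_k$ on $J$. Cauchy's theorem in the two quadrants gives, for all
$f\in H_+$,
\begin{equation}\label{eq:cauchy}
\int_{\bb R}h_kf\,dZ=\int_\Gamma c_ke_kf\,dZ+O(\|y\|\,\|f\|).
\end{equation}

\smallskip
\textit{Step 2: the functions $e_k$.} We bound from below the quantity
$$\mathcal Q=-2\Re\sum_{k=1}^p\int_{\bb R}h_k\tilde e_{k-1}\,dZ .$$
By \eqref{eq:r1} and (a), $\|F_k+\check e_{k-1}\|_I^2\le\|F_{k-1}\|_I^2+O(\Delta)$. So the contribution of $I$ to
$\mathcal Q$ is at least
\begin{equation}\label{eq:I}
\sum_{k=1}^p\big(\|e_{k-1}\|_I^2+\|F_k\|_I^2-\|F_{k-1}\|_I^2\big)-O(\Delta)\ \ge\ \sum_{k=0}^{p-1}\|e_k\|_I^2-O(\Delta).
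\end{equation}
After reflecting $-J$ onto $J$, the contribution of $J\cup(-J)$ is
$$2\Re\sum_{k=0}^p\int_Jb_k\,\overline{(\check e_{k-1}-e_k)}=2\Re\sum_{k=0}^p\int_Jb_k\bar d_k+O(\Delta).$$
We expand $|c_kb_k-d_k|^2=|\check c_{k-1}b_{k-2}|^2$, divide by $c_k$, and use (a) and (b). This gives
$$2\Re\, b_k\bar d_k\ge|d_k|^2+c_k|b_k|^2-c_{k-2}|b_{k-2}|^2 .$$
The last two terms telescope. By \eqref{eq:r3}, the contribution of $J\cup(-J)$ is thus at least
\begin{equation}\label{eq:J}
\|b_p\|^2+\sum_{k=0}^{p-1}\|e_k\|^2_{J\cup(-J)}-2\Re\sum_{k=1}^{p-1}\int_Je_k\tilde e_{k-1}\,dZ-O(\Delta).
\end{equation}
In the last integral we may replace $J$ by $\Gamma$. On the other hand, by \eqref{eq:cauchy},
$$\mathcal Q=-2\Re\sum_{k=1}^{p-1}\int_\Gamma c_ke_k\tilde e_{k-1}\,dZ+O(\Delta).$$
Comparing this with the sum of \eqref{eq:I} and \eqref{eq:J}, and then using (c), we obtain
\begin{align*}
\|b_p\|^2+\sum_{k=0}^{p-1}\|e_k\|^2
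&\le2\Re\sum_{k=1}^{p-1}\int_\Gamma(1-c_k)e_k\tilde e_{k-1}\,dZ+O(\Delta)\\
&\le\sum_{k=1}^{p-1}\|e_k\|\,\|e_{k-1}\|+O(\Delta).
\end{align*}
The form $\sum n_k^2-\sum n_kn_{k-1}$ in $p$ variables is one half of the Cartan form of $A_p$, which is positive definite.
Therefore $\|e_k\|^2$ and $\|b_p\|^2$ are $O(\Delta)$.

\smallskip
\textit{Step 3: the other functions.} We have $\|b_0\|^2\le\|e_0\|^2=O(\Delta)$. By \eqref{eq:r1} and induction on $k$,
also $\|F_k\|_I^2=O(\Delta)$. Hence
$$\sum_{k=1}^p\|h_k\|^2=2\sum_{k=1}^{p-1}\|b_k\|^2+O(\Delta).$$
By \eqref{eq:cauchy}, the component of $h_k$ in $H_-$ has norm $O(\sqrt\Delta)$. We apply \eqref{eq:half} to the product of
the components of $h_k$ and $\tilde h_{k+1}$ in $H_+$. For $1\le k\le p-1$ this yields
$$\|b_k\|^2=-\int_Jh_k\tilde h_{k+1}\,dZ\le\tfrac12\|h_k\|\,\|h_{k+1}\|+O(\sqrt\Delta\,\|x\|).$$
The positivity of the Cartan form now gives $\|h_k\|^2=O(\sqrt\Delta\,\|x\|)$. By \eqref{eq:r2} the same bound holds for
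$F_k$, and so for its projections $\rho_k$ and $S\hat\rho_k$. Finally, the pair $(\alpha_k,-\beta_k)$ has a jump of norm
$O(\sqrt\Delta)$ on $\Gamma$. Subtracting the Cauchy integral of the jump leaves an element of $H_+$ of norm at most
$\|h_k\|+O(\sqrt\Delta)$.

Altogether $\|x\|^2\le C\sqrt\Delta\,\|x\|$, that is, $\|x\|\le C^2\|y\|$.
\end{proof}

\begin{rem*}
Steps 1--3 use only (a), (b) and (c). They remain valid if the points $\pm1$ are merged at $0$, so that $I$ is empty,
$J=\bb R_+$ and $\Gamma=i\bb R_+$.
\end{rem*}

\subsection{From the boundary to the interior}

\begin{thm}\label{thm:inverse}
For $\Im\omega>0$ and $0\le\e\le1$, the operator $\A_\e(\omega)$ is invertible and $\|\A_\e(\omega)^{-1}\|\le C_0$.
\end{thm}
\begin{proof}
Call $\e$ \textit{good} if $\A_\e(\omega)^{-1}$ exists and is uniformly bounded in $\Im\omega>0$.

The value $\e=0$, for which $c_k\equiv1$, is good. Indeed, by subtracting a Cauchy integral from $(\alpha_k,-\beta_k)$ we
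reduce to data that vanish on $\Gamma$. Given a triple with $\alpha_k+\beta_k+e_k=0$ on $\Gamma$, put
$$(f_k,\hat f_{k+1})=
\begin{cases}(\alpha_k,\,-e_k-\alpha_k)&\mbox{in }D_2,\\(-e_k-\beta_k,\,\beta_k)&\mbox{in }D_1.\end{cases}$$
This is an isomorphism from the space of such triples onto $H_+\oplus H_+$. The remaining equations prescribe
$F_k-f_k$ and $\hat F_{k+1}-\hat f_{k+1}$ on $\bb R$. Their components in $H_-$ determine $\rho_k$ and $\hat\rho_{k+1}$.
Their components in $H_+$ then determine $f_k$ and $\hat f_{k+1}$. The bounds do not depend on $\omega$.

Let $\e$ be good. For fixed $y$, the function $x(\omega)=\A_\e(\omega)^{-1}y$ is bounded and holomorphic, with values in a
separable Hilbert space. By Fatou's theorem it has limits in norm at almost every real $\omega$, and is their Poisson
integral. By strong continuity the limits satisfy $\A_\e(\omega)x(\omega)=y$. Lemma \ref{lem:boundary} bounds them by
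$C_0\|y\|$. Hence $\|\A_\e(\omega)^{-1}\|\le C_0$ in the whole half-plane.

We have $\|\A_\e(\omega)-\A_{\e'}(\omega)\|\le C_1|\e-\e'|$, with $C_1$ independent of $\omega$. By the Neumann series,
every $\e'\in[0,1]$ within $1/(2C_0C_1)$ of a good value is good. So all values are good.
\end{proof}

\section{Poles of the Tritronqu\'ee Solution}

Let $\lambda\in\overline\Sigma$, $\lambda\ne0$. Then $|\arg t|\le\pi$, and
$$\omega=i\,t^{1/2}$$
lies in the closed upper half-plane. It is real exactly when $\lambda\in\partial\Sigma$. From now on $\e=1$.

\subsection{Absence of poles}\label{sec:absence}

For $0\le k\le p$ we define the $k$-th coordinate $v$ on the $z$ plane by
$$z=(-1)^k\,2a^p\cosh\sigma,\qquad\cosh\sigma=1+v/\omega .$$
Consecutive coordinates are related by $v\mapsto-v-2\omega$. Their upper half-planes are disjoint. They are separated by
a strip, which reduces to a line for real $\omega$. To entire functions $X$ we attach, for $1\le k\le p-1$,
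\begin{equation}\label{eq:pieces}
\begin{aligned}
e_k&=Y_k\,e^{-g(\sigma+i\pi k)} &&\mbox{in }\Im v>0,\\
\alpha_k&=(-1)^kX_k\,e^{-g(\sigma-i\pi k)} &&\mbox{in }D_2,\\
\beta_k&=(-1)^{k+1}X_{k+1}\,e^{-g(\sigma-i\pi k)} &&\mbox{in }D_1 .
\end{aligned}
\end{equation}
The open strip does not meet the two half-lines on which $z/2a^p$ is real and of modulus at least $1$. So in the strip we
can define, for $1\le k\le p$,
\begin{equation}\label{eq:sheets}
f_k=(-1)^kX_k\,e^{-g(s)},\qquad-\pi k<\Im s<-\pi(k-1).
\end{equation}
Let $F_k$ and $\hat F_k$ be the traces of $f_k$ on the real axes of the $k$-th and of the $(k-1)$-th coordinate. For real
$\omega$, the branches of $g$ in these traces are defined by continuity. The function $f_1$ continues to the $0$-th
half-plane as $-Y_0e^{-g(\sigma)}$, and $f_p$ continues to the $p$-th as $-Y_pe^{-g(\sigma+i\pi p)}$.

\textit{All the expressions \eqref{eq:A} vanish for these functions.} To see this, note that $tG=-v^2H$. By \eqref{eq:g2},
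the factor $e^{g(\sigma-i\pi k)-g(\sigma+i\pi k)}$ equals $c_k$ on $\bb R$ and $1/c_k$ on $\Gamma$. On $\bb R_-$ we have
$\Im\sigma>0$. There $f_k$ is evaluated at $s=\sigma-i\pi k$ and $f_{k+1}$ at $s=-\sigma-i\pi k$. On $\bb R_+$ the two values
of $s$ are exchanged. Since $g$ is even, each relation is either trivial or the definition of $Y_k$.

We next consider the behaviour at infinity. As $v\to\infty$, the points $s=\sigma\pm i\pi k$ have $\varphi=\psi\pm\pi k$, where
$$\psi=\arg v-\tfrac\pi2-\tfrac12\arg a+o(1).$$
So each function in \eqref{eq:pieces}, and likewise $Y_0$ and $Y_p$, is used in its $\varphi$-interval from \eqref{eq:m},
enlarged by at most
$$\tfrac12|\arg a|\le\frac\pi{4p+2}\le\delta_0 .$$
One of these inequalities is strict unless $p=2$ and $\lambda\in\partial\Sigma$. Apart from that case, Section
\ref{sec:monodromy} and \eqref{eq:g1} show that for a null solution all our functions are
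\begin{equation}\label{eq:decay}
O\big(|z|^{-\frac12-\frac1{2p}}\big).
\end{equation}
This includes the $f_k$. Indeed, at each end of the strip they are given by the analytic continuation of the relations
\eqref{eq:A}, and the estimates hold in slightly larger sectors.

In the remaining case, say $p=2$ and $\arg\lambda=-4\pi/5$, the half-planes are exactly $-2\pi/5\le\psi\le3\pi/5$. The only
relative exponential that is not uniformly small comes from \eqref{eq:diffTheta} with $k=1$ and $\psi=3\pi/5-\eta$,
$0\le\eta\le\pi/10$. The real part of its exponent is
$$-2b\,r^{5/2}\sin\tfrac{5\eta}2+2|\lambda|\,r^{1/2}\sin\tfrac\eta2 ,$$
which is $\le0$ for large $r$. So \eqref{eq:decay} still holds. The other ray is symmetric.

By \eqref{eq:decay}, a null solution defines an element $x\in\mathcal H$ with $\A_1(\omega)x=0$. Here $\rho_k$ and
$\hat\rho_k$ are obtained by splitting $f_k$ with Cauchy's formula. Lemma \ref{lem:boundary} and Theorem \ref{thm:inverse}
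give $x=0$. Hence $X=0$, and $\lambda$ is regular.

For $\lambda=0$ we repeat the construction made for $\omega>0$, with $z=(-1)^ke^{-i\pi p/(2p+1)}Z$ and with $\Theta$ in
place of $g$. The angles are the same, and the two vertices merge at $Z=0$. By \eqref{eq:diffTheta}, $\omega^2G$ is replaced by
$2bZ^{2+\theta}$. Properties (a) and (b) hold as before. Property (c) follows as in Lemma \ref{lem:H1}, with $\ell$ the ray
$\arg Z=\pi/(2+\theta)$. By the Remark, $\lambda=0$ is regular.

Thus every point of $\overline\Sigma$ is regular. Lemma \ref{lem:BA} provides a meromorphic solution $u$ of
\eqref{eq:string} that satisfies part (ii) of Theorem \ref{thm:main}.

\subsection{Asymptotics}

Let $\lambda\to\infty$ in a closed subsector of $\Sigma$, so that $\arg\omega$ stays in a compact subset of $(0,\pi)$. Let $X$
be the normalized solution. We compare it with
$$N(s)=a^{\frac{1-p}2}\Big(\frac{\sinh\theta s}{\sinh s}\Big)^{1/2}=\zeta^{\frac{1-p}2}\big(1+O(1/\zeta)\big),$$
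defined for $\Re s>0$ with the root positive for $s>0$. In \eqref{eq:pieces} and \eqref{eq:sheets} replace every product
$X_ke^{-g(s)}$ and $Y_ke^{-g(s)}$ by $N(s)$. In \eqref{eq:sheets}, $N$ is continued within the stated range of $\Im s$.

These model functions annihilate \eqref{eq:A} when the $c_k$ are replaced by $0$. As $N^2$ is even, only a sign needs to be
checked. Following the argument of $N$ along $\Im s=\pm\pi k$, we find for $1\le k\le p-1$ that
$$N(\sigma\pm i\pi k)\sim C_k\,e^{\pm i(\frac\pi4-\frac{\pi k}2)}\sigma^{-1/2},\qquad\sigma\to0 .$$
Hence $N(e^{\pm i\pi}\sigma-i\pi k)=\mp(-1)^kN(\sigma+i\pi k)$. These are the relations $F_k=-e_k$ on $\bb R_+$ and
$\hat F_{k+1}=-e_k$ on $\bb R_-$. Also, $N$ is holomorphic and even about $s=0$ and about $s=-i\pi p$. So the models of $f_1$
and $f_p$ continue to the same half-planes as $f_1$ and $f_p$.

The differences between the true and the model functions satisfy \eqref{eq:decay}, and are $O(|v|^{-1/4})$ at the vertices.
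They form an element $x\in\mathcal H$. The non-zero components of $\A_1(\omega)x$ are $-c_k$ times model functions. With
$|v|=|\omega|r$, Theorem \ref{thm:inverse} and Lemma \ref{lem:H} give
$$\|x\|^2\le C|a|^{1-p}|\omega|\int_0^\infty e^{-c|t|r^{3/2}}\frac{dr}{\sqrt r}=o\big(|a|^{1-p}|\omega|\big).$$
Let $\cosh s=z/2a^p$ range over a small neighbourhood of $2$. In the coordinate with $k=1$ we then have
$\Im v\le-c|\omega|$, and so $|\rho_1(v)|\le C|\omega|^{-1/2}\|x\|$. This means that
$$X_1=e^{g(s)}N(s)\,(1+o(1))$$
uniformly. For fixed $z$, the formula holds on a disc in $\lambda$ of radius comparable to $|\lambda|$. Cauchy's estimates and
\eqref{eq:g1} therefore give
$$\frac{\partial^nX_1}{X_1}=a^n(\xi^n+o(1)),\qquad\xi=-2i\cosh\theta s .$$
Since $(-i)^pz=a^pP(\xi)$, the equation $LX_1=(-i)^pzX_1$ becomes
$$\xi^p+o(1)+\sum_{j=2}^pU_j\,(\xi^{p-j}+o(1))=P(\xi).$$
Taking $p-1$ distinct values of $\xi$, we conclude that $U\to U^0$. Uniqueness is Lemma \ref{lem:unique} for the half-plane
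$\Re t\ge0$. This proves part (i).

\subsection{The sector is optimal}

Suppose that some open sector containing the ray $\arg t=\pi$ contains only finitely many poles. By Lemma \ref{lem:extend},
\eqref{eq:asym} then holds uniformly in $0\le\arg t\le\pi+\delta$ for some small $\delta>0$.

Let $\eta=e^{2\pi ip/(2p+1)}$ and $u^\flat_j(\lambda)=\eta^{-j}u_j(\lambda/\eta)$. By homogeneity and $\eta^{2p+1}=1$, $u^\flat$
solves \eqref{eq:string}. In closed subsectors of $0<\arg t<2\pi$ it satisfies
$$a^{-j}u^\flat_j\to(-1)^jU_j^0=U_j^0 .$$
Lemma \ref{lem:unique}, applied in the half-plane $\delta\le\arg t\le\pi+\delta$, gives $u=u^\flat$. Hence
$u_2\sim p\,(\lambda/6)^{1/p}$ for
$$-\frac{2\pi p}{2p+1}<\arg\lambda<\frac{4\pi p}{2p+1}.$$
This range is longer than $2\pi$, whereas $u_2$ is single-valued and $\lambda^{1/p}$ is not. This is a contradiction. The ray
$\arg t=-\pi$ is treated in the same way, with $\eta^{-1}$ in place of $\eta$. This proves part (iii) and completes the proof of
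Theorem \ref{thm:main}. \qed

\end{document}
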